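\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lf}{\mathsf{left}}
\newcommand{\rt}{\mathsf{right}}

\title{Finding Minimum-Cost Flows in Directed Planar Graphs\\
in Subquadratic Strongly Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a strongly polynomial algorithm for minimum-cost flow in directed planar graphs that runs in truly subquadratic time. On a planar network of size $n$ with arbitrary real capacities, costs and supplies, it takes $n^{17/9+o(1)}$ time deterministically, or $\Ot(n^{17/9})$ expected time. The only operations that it applies to real numbers are addition, subtraction and comparison. The best previous strongly polynomial bound was $O(n^2\log n)$, obtained from Orlin's algorithm [STOC'88 \& Oper.\ Res.'93] with linear-time planar shortest paths. The recent near-linear algorithms need integer data, and their running times grow with the length of the numbers.

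Our algorithm simplifies the network in large batches. It removes the dependence on the capacities by working in the primal graph, and the dependence on the costs by running the same procedure in the planar dual.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Shortest paths and maximum flow are the two basic network optimization problems. In directed planar graphs, both can be solved in near-linear time whatever the numbers in the input are. Shortest paths take $O(n)$ time for nonnegative real lengths \cite{HKRS97} and near-linear time for arbitrary real lengths \cite{FR06,KMW10}. A maximum $s,t$-flow with real capacities takes $O(n\log n)$ time \cite{BK09,Eri10}, and the version with many sources and sinks takes $O(n\log^3 n)$ time \cite{BKMNW17}. An earlier approach to maximum flow, due to Weihe \cite{Wei97}, first discards the arcs that lie on no simple $s,t$-path. Fakcharoenphol, Laekhanukit and Sukprasert \cite{FLS17} gave a linear-time algorithm for this simplification step and suggested simplification as a tool for further planar flow algorithms.

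The common generalization of the two problems, {\em minimum-cost flow}, has not followed. Tardos \cite{Tar85} gave the first strongly polynomial algorithm for it, that is, the first whose number of arithmetic operations does not depend on the numbers. After improvements by Fujishige \cite{Fuj86} and by Galil and Tardos \cite{GT88}, Orlin \cite{Orl93} reduced the work to $O(m\log n)$ shortest-path computations on a graph with $m$ arcs. Together with \cite{HKRS97}, this gives $O(n^2\log n)$ time on planar graphs. To our knowledge this has remained the best strongly polynomial bound for the planar case.

There has been great progress for {\em integer} data. Dong et al.~\cite{DGG22} solve planar instances in $\Ot(n\log^2 M)$ expected time, where $M$ bounds all the numbers. Almost-linear time is known even for general graphs when $M$ is polynomial \cite{CKL22,BCK23}. These bounds say nothing about real inputs. They are also at least quadratic when the numbers span many scales, as the capacities $2,4,\ldots,2^n$ do.

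In this paper we break the quadratic barrier for real inputs. The input is a planar digraph in which every arc $e$ has a real capacity $a(e)\ge 0$ and a real cost $c(e)$, and every vertex $v$ has a real supply $b(v)$. The goal is to find a function $f$ with $0\le f\le a$ and net outflow $b(v)$ at every vertex $v$ that minimizes $c\cdot f$, or to report that none exists. Throughout, $n$ is the {\em size} of the graph, meaning its number of vertices plus its number of arcs, and $\Ot$ hides powers of $\log n$.

The main ingredient is a batched form of network simplification. Where \cite{FLS17} deletes arcs that no path can use, we look for arcs that an optimal flow does use, and we tie their two ends together. Orlin's algorithm spends linear time or more on each such arc. We find many of them at once.

\subsection{Our Contributions}

\begin{theorem}
\label{thm:main}
Minimum-cost flow in a planar digraph of size $n$ with real capacities, costs and supplies can be solved deterministically in $n^{17/9+o(1)}$ time, and by a randomized algorithm in $\Ot(n^{17/9})$ expected time. Real numbers are only added, subtracted and compared.
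\end{theorem}

The bound improves if one side of the input is integral. Call a family of numbers {\em short} if they are integers of absolute value $n^{O(1)}$.

\begin{theorem}
\label{thm:onesided}
If the costs are short, or if the capacities and the supplies are short, then the bounds of Theorem~\ref{thm:main} improve to $n^{5/3+o(1)}$ and $\Ot(n^{5/3})$. The remaining data may be arbitrary reals.
\end{theorem}

Theorem~\ref{thm:main} also covers convex piecewise-linear arc costs on bounded intervals, with $O(n)$ linear pieces in total, because each piece can be represented by a parallel arc. It also solves the simplification problem that corresponds to minimum-cost flow.

\begin{corollary}
\label{cor:useless}
Within the bounds of Theorem~\ref{thm:main}, one can find all arcs that carry no flow in any minimum-cost flow.
\end{corollary}

We do not reach near-linear time, and we do not improve the known bounds for the special cases of shortest paths and maximum flow.

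\subsection{Related Work}

Before \cite{DGG22}, subquadratic planar algorithms were given for bounded integer data by Imai and Iwano \cite{II90}, and for unit capacities with integer costs by Karczmarz and Sankowski \cite{KS19}. For real data, subquadratic bounds were known in special cases, including weighted matching \cite{LT80} and outerplanar networks \cite{KN13}. In general graphs, recent work gives almost-linear time for shortest paths with real lengths \cite{HLLZ26} and a combinatorial minimum-cost flow algorithm for dense graphs \cite{HJS26}. A faster shortest-path routine does not by itself bring Orlin's algorithm below quadratic time.

We use several known ideas. Solving a rounded instance in order to fix variables is due to Tardos \cite{Tar85}, and the form in which supplies are rounded comes from \cite{Fuj86,GT88}. Dadush, Natura and V\'egh \cite{DNV20} combined this framework with fast weakly polynomial solvers. Charging augmentations to contractions is Orlin's idea \cite{Orl93}, and his maximum flow algorithm \cite{Orl13} also moves to a compressed network when few vertices are active. We compress with the dense distance graphs of Fakcharoenphol and Rao \cite{FR06}, and we rebuild them periodically, as dynamic distance oracles do. Kaplan and Nussbaum \cite{KN13} showed that planar duality exchanges the costs and the capacities of a minimum-cost flow problem.

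What is new is a reduction that achieves $\Omega(K)$ contractions with one $K$-terminal problem and one problem with short supplies (Lemma~\ref{lem:reduction}), and its nested use in the primal and the dual graph.

\section{Preliminaries and Background}
\label{sec:prelim}

Parallel arcs are allowed. We charge unit time for adding, subtracting or comparing two reals, and for standard operations on words of $O(\log n)$ bits. An integer with polylogarithmically many bits can be moved between the two representations in polylogarithmic time, by repeated doubling and binary search. After $t$ steps, every real in memory is an integer combination of $1$ and the input numbers, with coefficients at most $2^t$. A polynomial-time algorithm in this model is therefore strongly polynomial.

\subsection{Networks, Flows and Potentials}

Section~\ref{sec:preprocessing} removes the capacities, so we work with the following objects. A {\em network} $\N=(G,c,b)$ consists of a strongly connected digraph $G$ without loops, costs $c\ge0$, and a {\em supply vector} $b$, which is a real vector on the vertices with sum zero. A vertex with $b(v)\ne0$ is a {\em terminal}. For a vector $x$ on the arcs, $\dv x(v)$ denotes the net outflow at $v$. A {\em flow} is a vector $x\ge0$ with $\dv x=b$. It is {\em optimal} if it minimizes $c\cdot x$.

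A {\em potential} is a real vector $\pi$ on the vertices. It defines the {\em reduced costs}
\[
c^\pi(uv)=c(uv)+\pi(u)-\pi(v).
\]
The potential is {\em feasible} if $c^\pi\ge0$, and an arc $e$ is {\em tight} if $c^\pi(e)=0$. Every flow satisfies $c\cdot x=c^\pi\cdot x-b\cdot\pi$. A feasible potential is {\em optimal} if it minimizes $b\cdot\pi$ among the feasible potentials.

By linear programming duality, optimal flows and optimal potentials exist. A flow $x$ and a feasible potential $\pi$ are both optimal if and only if $x$ vanishes on all arcs that are not tight. We then call $(x,\pi)$ an {\em optimal pair}, and to {\em solve} a network is to find such a pair. An arc is {\em forced} if it is tight under every optimal potential. In particular, an arc is forced if some optimal flow uses it.

\subsection{Basic Subroutines}

We use three published results as black boxes. The first two apply only additions, subtractions and comparisons to their real inputs.

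\begin{theorem}[\cite{KMW10,MN95}]
\label{thm:planar}
In a planar digraph with real lengths and no negative cycle, single-source distances can be computed in $\Ot(n)$ time. In a planar digraph with real capacities and supplies, a feasible flow can be found in $\Ot(n)$ time if one exists.
\end{theorem}

So an optimal potential of a planar network can be completed to an optimal pair in $\Ot(n)$ time: find a feasible flow with capacity $\|b\|_1$ on the tight arcs and capacity $0$ on the others. Conversely, an optimal flow can be completed to an optimal pair by computing distances in its residual graph. The potential found in this way is integral if the costs are.

\begin{theorem}[\cite{FR06,Kle05,KMS13,KMNS17}; see also {\cite[Sections 3 and 4]{Kar24}}]
\label{thm:ddg}
Let $G$ be a simple triangulated plane graph on $p$ vertices, with a nonnegative length for each direction of each edge, and let $1\le r\le p$. In $\Ot(p)$ time one can cover the edges by $O(p/r)$ connected subgraphs, called {\em pieces}, and build a data structure, with the following properties.
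\begin{itemize}
\item Each piece $P$ has $O(r)$ vertices. The set $\partial P$ of vertices that it shares with other pieces has size $O(\sqrt r)$.
\item Let $D_0$ be the union, over all pieces $P$, of the complete digraphs on $\partial P$ weighted by the distances in $P$. Suppose that we are given a list $A$ of further arcs, possibly with new endpoints and negative lengths, a potential feasible for $D_0+A$, and a source. Then a shortest-path tree of $D_0+A$ can be computed in $\Ot(p/\sqrt r+|A|)$ time.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{BCK23,DGG22}]
\label{thm:short}
A minimum-cost flow in a planar digraph with short capacities, costs and supplies can be computed deterministically in $n^{1+o(1)}$ time, and by a randomized algorithm in $\Ot(n)$ expected time.
\end{theorem}

We write $\tau_0(n)\ge n$ for either of these two bounds. The theorem applies to networks in our sense, since giving every arc the capacity $\|b\|_1$ does not change the optimal cost.

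\subsection{Proximity}

The following fact is standard. We include its short proof.

\begin{lemma}
\label{lem:proximity}
Let $(G,c,b)$ be a network, let $\hat b$ be a supply vector with $\|b-\hat b\|_1\le\eta$, and let $\hat x$ be an optimal flow of $(G,c,\hat b)$. Then every arc $e$ with $\hat x(e)>\eta$ is forced in $(G,c,b)$.
\end{lemma}
\begin{proof}
Among the optimal flows of $(G,c,b)$, choose $x$ to minimize $\|x-\hat x\|_1$. Decompose $x-\hat x$ conformally into path flows and cycle flows. That is, each term uses an arc forward only if $x>\hat x$ on it, and backward only if $x<\hat x$ on it. The paths run from vertices with $b>\hat b$ to vertices with $b<\hat b$, so their total value is at most $\eta$.

Suppose that there is a cycle term $y$. Then $\hat x+y$ is a flow for $\hat b$, and so $c\cdot y\ge0$. Hence $x-y$ is an optimal flow for $b$ that is closer to $\hat x$, a contradiction. Thus there are only path terms, and $x(e)\ge\hat x(e)-\eta>0$.
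\end{proof}

\section{Overview of Our Algorithm}
\label{sec:overview}

We search for an optimal potential. Once an arc is known to be forced, the potentials of its two ends differ by a known amount, and the two ends can be treated as one vertex. If we solve the network with slightly wrong supplies, then Lemma~\ref{lem:proximity} reveals forced arcs. After tying their ends together, all remaining supplies are about as small as the error that we made (Section~\ref{sec:tying}).

There are two cheap ways to be slightly wrong. We can keep only the $K$ largest supplies. A planar network with $K$ terminals can be solved in $\Ot(n+K\sqrt{nK})$ time, even with real data (Section~\ref{sec:sparse}). This helps when the large supplies lie on many different scales. We can also round all supplies to short integers. This helps when many of them lie on the same scale. Doing the first and then the second always eliminates $K/2$ terminals (Section~\ref{sec:reduction}).

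The result is a reduction from real supplies to short supplies that does not care what the costs are. We use it twice.
\begin{enumerate}
\item For short costs, it reduces the problem to Theorem~\ref{thm:short}. This gives the exponent $5/3$.
\item Planar duality exchanges costs and supplies. So real costs with short supplies can be handled with the exponent $5/3$ as well.
\item For real costs, it reduces the problem to the case in item 2. This gives the exponent $17/9$.
\end{enumerate}

\section{Preprocessing the Graph}
\label{sec:preprocessing}

We turn the input into planar networks in two standard steps.

\paragraph*{Step 1: Remove the capacities.}
Replace each arc $e=uv$ by a new vertex $w_e$ of supply $-a(e)$, an arc $uw_e$ of cost $\max\{c(e),0\}$, and an arc $vw_e$ of cost $\max\{-c(e),0\}$. Increase the supply of $v$ by $a(e)$. A value $f(e)\in[0,a(e)]$ corresponds to sending $f(e)$ along $uw_e$ and $a(e)-f(e)$ along $vw_e$. This is a bijection between the feasible solutions, and it changes the objective by a constant. The underlying graph has only been subdivided, so it is still planar.

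\paragraph*{Step 2: Make the graph strongly connected.}
We treat each weakly connected component separately. If its supplies do not sum to zero, then the input is infeasible. Otherwise we apply the next lemma.

\begin{lemma}
\label{lem:connect}
Let $G$ be a weakly connected planar digraph without loops, with costs $c\ge0$ and a supply vector $b$. For every arc add a reverse arc of cost $M=1+\sum_e c(e)$. The result is a planar network. If $G$ has a flow, then no optimal flow of this network uses a new arc.
\end{lemma}
\begin{proof}
Planarity and strong connectivity are clear. Let $x'$ be a flow in $G$, and let $x$ be a flow that uses a new arc. In a conformal decomposition of the circulation $x'-x$ into cycles, new arcs are used only backward, and some cycle uses one. This cycle costs at most $-M+\sum_e c(e)<0$ per unit. Adding it to $x$ gives a cheaper flow.
\end{proof}

So an optimal pair of the network either shows that $G$ has no flow, or restricts to an optimal pair of $G$. The two steps take linear time and produce networks of total size $O(n)$. Short costs remain short. Short capacities and supplies turn into short supplies.

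\section{Tying Forced Arcs}
\label{sec:tying}

This section does not use planarity. Fix a network $\N=(G,c,b_0)$ of size $n$, and let $\Lambda$ be the smallest power of two that exceeds $2n^2$.

A {\em state} is a pair $(F,\pi)$. Here $F$ is a set of forced arcs that forms a forest when directions are ignored, and $\pi$ is a feasible potential under which all arcs of $F$ are tight. The vertex sets of the trees of $F$, including isolated vertices, are the {\em clusters}. We start from the state $(\emptyset,0)$.

The {\em reduced network} of a state is defined as follows.
\begin{itemize}
\item Its graph is $G$ together with a reverse arc for each arc of $F$.
\item The arcs of $G$ have the costs $c^\pi$, and the reverse arcs have cost $0$.
\item The total supply of each cluster is placed on one vertex of the cluster, and its other vertices get supply $0$.
\end{itemize}
We write $b$ for the supply vector of the current reduced network. This network has fewer than $n$ arcs, and it is planar if $G$ is. We add reverse arcs instead of contracting so that $G$ itself never changes, which matters in Section~\ref{sec:sparse}.

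\begin{lemma}
\label{lem:reduced}
A potential $\rho$ is optimal for the reduced network if and only if $\pi+\rho$ is optimal for $\N$. In particular, if $b=0$ then $\pi$ is optimal for $\N$.
\end{lemma}
\begin{proof}
The potential $\rho$ is feasible for the reduced network if and only if $\pi+\rho$ is feasible for $\N$ and makes $F$ tight. Such a $\rho$ is constant on each cluster, so
\[
b\cdot\rho=b_0\cdot\rho=b_0\cdot(\pi+\rho)-b_0\cdot\pi .
\]
The arcs of $F$ are forced, so requiring them to be tight excludes no optimal potential of $\N$. The two minimization problems therefore have corresponding minimizers.
\end{proof}

\paragraph*{PROCEDURE 1: $\textsc{Tie}(\hat b,\eta)$.}
The input is a supply vector $\hat b$ and a number $\eta\ge\|b-\hat b\|_1$. Find an optimal pair $(\hat x,\rho)$ of the reduced network with $b$ replaced by $\hat b$. Replace $\pi$ by $\pi+\rho$. Then scan the arcs $e$ with $\hat x(e)>\eta$, and add $e$ to $F$ whenever its ends lie in different clusters.

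\begin{lemma}
\label{lem:tie}
$\textsc{Tie}(\hat b,\eta)$ produces a state in which every supply has absolute value at most $n\eta$.
\end{lemma}
\begin{proof}
Both ends of a reverse arc lie in the same cluster, so only arcs of $G$ are added to $F$. By Lemma~\ref{lem:proximity} they are forced in the reduced network, and by Lemma~\ref{lem:reduced} they are forced in $\N$. They are tight under $\pi+\rho$ because they carry flow in $\hat x$. Since $\rho$ is feasible for the reduced network, $\pi+\rho$ is feasible for $\N$ and keeps the old arcs of $F$ tight. So we have a state.

Let $X$ be a new cluster. Every arc with exactly one end in $X$ carries at most $\eta$ in $\hat x$. Hence $|\hat b(X)|\le(n-1)\eta$, and so $|b(X)|\le n\eta$.
\end{proof}

\paragraph*{PROCEDURE 2: $\textsc{Round}(\theta)$.}
The input is a number $\theta>0$. Put $\delta=\theta/\Lambda$, and let $v_1$ be a vertex that maximizes $|b|$. For $v\neq v_1$, let $z(v)$ be $b(v)/\delta$ rounded toward zero. Choose $z(v_1)$ so that $z$ sums to zero. Run $\textsc{Tie}(\delta z,\,2n\delta)$. To do so, solve the reduced network with the integer supplies $z$, and use the arcs whose flow exceeds $2n$.

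\begin{lemma}
\label{lem:round}
After $\textsc{Round}(\theta)$, every supply has absolute value less than $\theta$. In terms of the supplies $b$ before the call, $z$ vanishes wherever $|b|<\theta/\Lambda$, and $\|z\|_\infty\le n\Lambda\|b\|_\infty/\theta$.
\end{lemma}
\begin{proof}
The error at each $v\ne v_1$ is less than $\delta$, and the error at $v_1$ is at most the sum of the others. So $\|b-\delta z\|_1\le 2n\delta$, and the call to \textsc{Tie} is legal. By Lemma~\ref{lem:tie}, the new supplies are at most $2n^2\delta<\theta$ in absolute value. The claims about $z$ follow from its definition. For the entry $z(v_1)$, note that $|b(v_1)|<\delta$ implies $z=0$.
\end{proof}

The procedure needs no division. We will always have $\theta=\beta/\Lambda^j$ for a stored real $\beta$ and an integer $j\ge0$. Then $z(v)$ is the integer part of $\Lambda^{j+1}b(v)/\beta$. This number will have $O(\log^2n)$ bits, and binary long division finds it with $O(\log^2 n)$ additions, subtractions and comparisons.

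Our measure of progress is the number of terminals of the reduced network.

\begin{lemma}
\label{lem:count}
Suppose that $q$ terminals have $|b|\ge\theta$, and that after some calls to \textsc{Tie} all supplies have absolute value less than $\theta$. Then the number of terminals has dropped by at least $q/2$.
\end{lemma}
\begin{proof}
The supply of a new cluster is the sum of the supplies of the old terminals in it. So each of the $q$ terminals shares its new cluster with another old terminal. A cluster with $i\ge2$ old terminals now contains at most one terminal, a loss of at least $i-1\ge i/2$. No cluster gains a terminal.
\end{proof}

\section{The Sparse Case: Networks with Few Terminals}
\label{sec:sparse}

In this section we prove the following lemma.

\begin{lemma}
\label{lem:sparse}
A planar network of size $n$ with $k$ terminals and real costs and supplies can be solved deterministically in $\Ot(n+k\sqrt{nk})$ time. If the costs are integers, then so is the potential returned.
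\end{lemma}

The case $k=0$ is trivial. Otherwise we compress the graph to $O(\sqrt{nk})$ vertices, and then solve the compressed network with $\Ot(k)$ shortest-path computations.

\subsection{Compressing the Graph}

\begin{lemma}
\label{lem:compress}
In $\Ot(n)$ time one can construct a digraph $D$ of size $O(n)$, with nonnegative lengths, on a vertex set $W\subseteq V(G)$, such that:
\begin{enumerate}
\item $W$ contains all terminals, and $|W|=O(\sqrt{nk})$.
\item $\dist_D(u,v)=\dist_G(u,v)$ for all $u,v\in W$.
\item Given $O(|W|)$ further arcs on $W$ and a potential feasible for $D$ and these arcs, a shortest-path tree of the enlarged graph can be computed in $\Ot(\sqrt{nk})$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ have $p$ vertices, where we may assume $p\ge3$. Keep only the cheapest among parallel arcs, and triangulate the underlying simple graph. Give every missing direction of an edge a length larger than the sum of all costs. Since $G$ is strongly connected, no distance changes. Apply Theorem~\ref{thm:ddg} with $r=\lceil p/k\rceil$.

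For a piece $P$, let $T_P$ be the set of terminals in $V(P)\setminus\partial P$, and let $k_P=|T_P|$. We obtain $D$ by adding arcs to $D_0$ as follows.
\begin{itemize}
\item If $k_P\le\sqrt r$, join each vertex of $T_P$ in both directions to each other vertex of $\partial P\cup T_P$. Each new arc is weighted by the corresponding distance in $P$.
\item If $k_P>\sqrt r$, add all vertices and arcs of $P$.
\end{itemize}
In both cases we add $O(k_P\sqrt r)$ vertices and arcs. The total is $O(k\sqrt r)=O(\sqrt{nk})$. The graph $D_0$ has $O(p/\sqrt r)=O(\sqrt{nk})$ vertices and $O(p)$ arcs. Two runs of Dijkstra's algorithm in $P$ for each vertex of $T_P$ give the new lengths, in total time $\Ot(kr)=\Ot(n)$. This proves the first item, and the third follows from Theorem~\ref{thm:ddg}.

Every arc of $D$ has the length of a walk in the triangulated graph. Conversely, cut a shortest path between two vertices of $W$ at all vertices of $W$. Each part lies inside one piece, and $D$ has an arc between its ends that is no longer than the part. This proves the second item.
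\end{proof}

We regard $D$ as a network with the given supplies, and we apply Section~\ref{sec:tying} to it. Its reduced networks are stored implicitly, as $D$ together with $F$ and $\pi$.

\subsection{Integer Supplies}

The next lemma is the scaling method of Edmonds and Karp \cite{EK72}. We keep the support of the flow acyclic so that the residual graph has few extra arcs.

\begin{lemma}
\label{lem:scaling}
Consider a reduced network of $D$. Let $z$ be an integer supply vector with at most $q\ge 1$ nonzero entries, each of $O(\log^2n)$ bits. An optimal pair for $z$, in which at most $|W|$ arcs carry flow, can be found in $\Ot(q\sqrt{nk})$ time.
\end{lemma}
\begin{proof}
Choose $L=O(\log^2n)$ with $\|z\|_\infty<2^L$. We may assume $z\ne0$, and we fix a vertex $v_1$ with $z(v_1)\ne0$. For $v\ne v_1$, let $z_i(v)$ be $z(v)$ rounded toward zero to a multiple of $2^i$. Choose $z_i(v_1)$ so that $z_i$ sums to zero. Then $z_L=0$ and $z_0=z$. Outside $v_1$, the entries of $z_i-z_{i+1}$ are $0$ or $\pm2^i$. Hence $z_i-z_{i+1}$ is a sum of at most $q$ vectors of the form $2^i(\mathbf 1_s-\mathbf 1_t)$.

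We add these vectors to the supplies one at a time, for $i=L-1,\ldots,0$. We maintain an optimal pair $(x,\rho)$, initially $(0,0)$, in which all flow values are multiples of $2^i$ and the support of $x$ is a forest.

To add $2^i(\mathbf 1_s-\mathbf 1_t)$, form the residual graph, which consists of all arcs and the reverses of the arcs in the support. The potential $\rho$ is feasible for this graph. Compute the distances from $s$ under the reduced costs, and add them to $\rho$. The new $\rho$ is still feasible for the residual graph, so the support is still tight. In addition, a shortest $s,t$-path $Q$ is now tight.

We reroute $Q$ as follows, treating vertices outside the support as trivial trees. Starting from $s$, walk inside the current tree of the support to the last vertex of $Q$ in that tree. Unless this vertex is $t$, follow the next arc of $Q$ into a new tree, and repeat. The resulting path is tight and enters each tree at most once. So its union with the support is a forest. Send $2^i$ units along it. Any arc that is used backward carries at least $2^i$ units, so the invariants are preserved.

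There are at most $qL$ augmentations. Each residual graph consists of $D$ and at most $2|W|$ further arcs, namely the reverses of $F$ and of the support. Under the original lengths of $D$, negated on reversed arcs, $\pi+\rho$ is feasible for it. By Lemma~\ref{lem:compress}, each augmentation takes $\Ot(\sqrt{nk})$ time.
\end{proof}

\subsection{Real Supplies (Proof of Lemma~\ref{lem:sparse})}

\paragraph*{The Algorithm.}
Let $\Lambda=O(n^2)$ be the parameter of Section~\ref{sec:tying} for the network $D$. Starting from the state $(\emptyset,0)$, repeat the following while $b\ne0$.
\begin{enumerate}
\item Put $\beta=\|b\|_\infty$. For $j\ge0$, let $q_j$ be the number of terminals with $|b|\ge\beta/\Lambda^j$.
\item Find the smallest $j\ge0$ with $q_{j+1}\le2q_j$.
\item Run $\textsc{Round}(\beta/\Lambda^j)$, using Lemma~\ref{lem:scaling} to solve the integer network.
\end{enumerate}
When $b=0$, the potential $\pi$ is optimal for $D$ by Lemma~\ref{lem:reduced}. Extend it to $G$ by the formula
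\[
\pi(v)=\min_{w\in W}\bigl(\pi(w)+\dist_G(w,v)\bigr),
\]
and complete it to an optimal pair with Theorem~\ref{thm:planar}.

\paragraph*{Correctness.}
The extension is feasible for $G$. It agrees with $\pi$ on $W$, because $\pi$ is feasible for $D$ and $D$ preserves distances. Conversely, every feasible potential of $G$ restricts to a feasible potential of $D$. The objective depends only on the values at the terminals, which lie in $W$. So the extension is optimal for $G$. It is obtained from the costs by additions and subtractions, so it is integral if they are.

\paragraph*{Running Time Analysis.}
We have $1\le q_0\le q_1\le\cdots\le k$. Hence the index found in Step~2 satisfies $j\le\log_2k$. By Lemma~\ref{lem:round}, the vector $z$ in Step~3 has at most $q_{j+1}$ nonzero entries. They have absolute value $O(n\Lambda^{j+1})$, so they have $O(\log^2n)$ bits. By Lemma~\ref{lem:scaling}, the iteration takes $\Ot(q_{j+1}\sqrt{nk})$ time. This includes the $\Ot(|W|)$ time for Steps 1 and 2 and for updating the state.

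By Lemmas~\ref{lem:round} and~\ref{lem:count}, the iteration eliminates at least $q_j/2\ge q_{j+1}/4$ terminals. So the values $q_{j+1}$ of all iterations sum to at most $4k$, and the loop takes $\Ot(k\sqrt{nk})$ time. The compression, the extension (one run of Dijkstra's algorithm) and the completion take $\Ot(n)$ time. \qed

\section{The General Case: Networks with Many Terminals}
\label{sec:general}

\subsection{Reducing Real Supplies to Short Supplies}
\label{sec:reduction}

\begin{lemma}
\label{lem:reduction}
Let $1\le K\le n$ be an integer. A planar network of size $n$ can be solved in
\[
\Ot\!\left(n^{3/2}K^{1/2}+n^2/K\right)
\]
deterministic time plus at most $2n/K$ calls to a solver for planar networks of size at most $2n$ with short supplies. If the original costs are short and the solver returns integral potentials, then the costs in all calls are short as well.
\end{lemma}

\paragraph*{The Algorithm.}
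Starting from the state $(\emptyset,0)$, repeat the following while the reduced network has more than $K$ terminals.
\begin{enumerate}
\item Number the terminals so that $|b(v_1)|\ge|b(v_2)|\ge\cdots$, and put $\theta=|b(v_{K+1})|>0$.
\item Let $\hat b$ agree with $b$ on $v_2,\ldots,v_K$ and vanish outside $\{v_1,\ldots,v_K\}$. Choose $\hat b(v_1)$ so that $\hat b$ sums to zero. Run $\textsc{Tie}(\hat b,2n\theta)$, using Lemma~\ref{lem:sparse} to find the optimal pair.
\item Run $\textsc{Round}(\theta)$, with the same $\theta$, using the given solver.
\end{enumerate}
When at most $K$ terminals remain, solve the reduced network by Lemma~\ref{lem:sparse}. Add the resulting potential to $\pi$, and complete the sum to an optimal pair with Theorem~\ref{thm:planar}.

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Step~2 moves at most $n$ supplies to $v_1$, each of absolute value at most $\theta$. So $\|b-\hat b\|_1\le2n\theta$, and the call to \textsc{Tie} is legal. The final potential is optimal by Lemma~\ref{lem:reduced}.

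After Step~2, Lemma~\ref{lem:tie} bounds all supplies by $2n^2\theta<\Lambda\theta$ in absolute value. By Lemma~\ref{lem:round}, the integer supplies in Step~3 are therefore at most $n\Lambda^2=O(n^5)$ in absolute value. So they are short.

At the start of an iteration, at least $K+1$ terminals have $|b|\ge\theta$. After Step~3, none has. By Lemma~\ref{lem:count}, the iteration eliminates more than $K/2$ terminals. Hence there are at most $2n/K$ iterations. Each makes one call to the solver and otherwise takes $\Ot(n+K\sqrt{nK})$ time, as does the final step. This gives the stated bound.

Finally, suppose that the original costs are integers with sum $C$, and that the solver returns integral potentials. By induction, $\pi$ is always integral. It is feasible for the original network, which is strongly connected, so $|\pi(u)-\pi(v)|\le C$ for all $u$ and $v$. Hence every cost of every reduced network is an integer between $0$ and $2C$.
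\end{proof}

\subsection{Short Costs}

\begin{lemma}
\label{lem:shortcosts}
A planar network with short costs and real supplies can be solved in $\Ot(n^{2/3}\tau_0(n))$ time.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:reduction} with $K=\lceil n^{1/3}\rceil$. As the solver, use Theorem~\ref{thm:short}, followed by the distance computation of Theorem~\ref{thm:planar}, which returns an integral potential. In every call both the costs and the supplies are short. There are $O(n^{2/3})$ calls, and the remaining work is $\Ot(n^{5/3})$.
\end{proof}

\subsection{Short Supplies}

We now exchange the roles of costs and supplies. The argument is the duality of Kaplan and Nussbaum \cite{KN13}, in its uncapacitated form.

\begin{lemma}
\label{lem:shortsupplies}
A planar network with real costs and short supplies can be solved in $\Ot(n^{2/3}\tau_0(n))$ time.
\end{lemma}
\begin{proof}
Let the network be $(G,c,z)$, and embed $G$ in the plane. First we compute some flow $x_0$. Fix a root, send all positive supplies to it along an in-arborescence, and serve all negative supplies from it along an out-arborescence. This takes linear time, and $x_0$ is an integer vector with $0\le x_0\le\|z\|_1$.

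Let $G^*$ be the dual graph. For each arc $e$ of $G$ it has an arc from the face $\lf(e)$ to the face $\rt(e)$, and we identify the two arc sets. The graph $G^*$ is planar and weakly connected. It has no loops, because $G$ has no bridges. We use two standard facts about a connected plane graph.
\begin{itemize}
\item[(a)] For every potential $h$ on the faces, the vector $e\mapsto h(\lf(e))-h(\rt(e))$ is a circulation in $G$.
\item[(b)] Every circulation in $G^*$ has the form $uv\mapsto\pi(u)-\pi(v)$ for a potential $\pi$ on $V(G)$. This potential can be computed along a spanning tree.
\end{itemize}
Give $G^*$ the {\em costs} $x_0$ and the {\em supplies} $b^*=\dv_{G^*}c$. The costs are short and nonnegative. There is a flow for $b^*$, namely $c$ itself. So Lemmas~\ref{lem:connect} and~\ref{lem:shortcosts} produce an optimal pair $(y,h)$ of $(G^*,x_0,b^*)$ within the claimed time. Define
\[
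x(e)=x_0(e)+h(\lf(e))-h(\rt(e)).
\]
This is the reduced cost of $e$ in $G^*$. Hence $x\ge0$, and $x(e)\,y(e)=0$ for every arc $e$. By (a), $x$ is a flow of $(G,c,z)$.

The vector $y-c$ is a circulation in $G^*$. By (b), we obtain a potential $\pi$ on $V(G)$ with $c^\pi=y\ge0$. So $\pi$ is feasible, and $x$ vanishes on all arcs that are not tight. Therefore $(x,\pi)$ is an optimal pair of $(G,c,z)$.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Preprocess the input as in Section~\ref{sec:preprocessing}, and apply Lemma~\ref{lem:shortcosts} or Lemma~\ref{lem:shortsupplies}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Preprocess the input, and apply Lemma~\ref{lem:reduction} with Lemma~\ref{lem:shortsupplies} as the solver. The running time is
\[
\Ot\!\left(n^{3/2}K^{1/2}+\frac nK\cdot n^{2/3}\,\tau_0(n)\right).
\]
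For $K=\lceil n^{7/9}\rceil$ this is $\Ot(n^{17/9}+n^{8/9}\tau_0(n))$. The two choices of $\tau_0$ give the two bounds. Randomness is used only inside Theorem~\ref{thm:short}, and the number of calls to it is bounded in the worst case, so expected times add up. That theorem is applied only to short integers. All other steps use only addition, subtraction and comparison on reals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:useless}]
Assume that the input is feasible, and let $(x,\pi)$ be an optimal pair of the preprocessed network. The optimal flows are exactly the flows that use only tight arcs. Let $R$ consist of the tight arcs and the reverses of the arcs with $x>0$.

Consider an arc with $x=0$. If it is tight and lies on a directed cycle of $R$, then pushing a small amount around that cycle gives an optimal flow that uses it. Conversely, if an optimal flow $x'$ uses it, then a conformal decomposition of $x'-x$ contains such a cycle. So one computation of strongly connected components finds all arcs used by some optimal flow. An input arc $e=uv$ is used by some minimum-cost flow if and only if $uw_e$ is among them.
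\end{proof}

\section{Conclusions and Open Problems}

We showed that minimum-cost flow in directed planar graphs can be solved in truly subquadratic strongly polynomial time. The algorithm finds forced arcs in batches, and it runs the same reduction in the primal and in the dual graph.

The main open question is whether near-linear time is possible, as it is for planar shortest paths and maximum flow. Lemma~\ref{lem:reduction} isolates two ways to make progress. One is a faster solver for real costs and short supplies. Any solver for that case with running time $n^{\alpha}$, where $\alpha\ge1$, gives $\Ot(n^{(4+\alpha)/3})$ for the general problem, so a near-linear solver would give the exponent $5/3$. The other is a faster algorithm for networks with few terminals, which would improve both levels of our construction.

A second question concerns larger classes of graphs. On a surface of positive genus, a circulation need not come from a potential on the faces, so Lemma~\ref{lem:shortsupplies} does not carry over directly. It would be interesting to obtain a subquadratic strongly polynomial bound for every fixed surface and, beyond that, for all sparse graphs.

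\begin{thebibliography}{BKMNW17}

\bibitem[BCK+23]{BCK23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow.
In {\em FOCS}, 2023.

\bibitem[BK09]{BK09}
G.~Borradaile and P.~N. Klein.
An $O(n\log n)$ algorithm for maximum $st$-flow in a directed planar graph.
{\em J. ACM}, 56(2), 2009.

\bibitem[BKMNW17]{BKMNW17}
G.~Borradaile, P.~N. Klein, S.~Mozes, Y.~Nussbaum, and C.~Wulff-Nilsen.
Multiple-source multiple-sink maximum flow in directed planar graphs in near-linear time.
{\em SIAM J. Comput.}, 46(4), 2017.

\bibitem[CKL+22]{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
In {\em FOCS}, 2022.

\bibitem[DGG+22]{DGG22}
S.~Dong, Y.~Gao, G.~Goranci, Y.~T. Lee, R.~Peng, S.~Sachdeva, and G.~Ye.
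Nested dissection meets IPMs: Planar min-cost flow in nearly-linear time.
In {\em SODA}, 2022.

\bibitem[DNV20]{DNV20}
D.~Dadush, B.~Natura, and L.~A. V\'egh.
Revisiting Tardos's framework for linear programming: Faster exact solutions using approximate solvers.
In {\em FOCS}, 2020.

\bibitem[EK72]{EK72}
J.~Edmonds and R.~M. Karp.
Theoretical improvements in algorithmic efficiency for network flow problems.
{\em J. ACM}, 19(2), 1972.

\bibitem[Eri10]{Eri10}
J.~Erickson.
Maximum flows and parametric shortest paths in planar graphs.
In {\em SODA}, 2010.

\bibitem[FLS17]{FLS17}
J.~Fakcharoenphol, B.~Laekhanukit, and P.~Sukprasert.
Finding all useless arcs in directed planar graphs.
arXiv:1702.04786, 2017.

\bibitem[FR06]{FR06}
J.~Fakcharoenphol and S.~Rao.
Planar graphs, negative weight edges, shortest paths, and near linear time.
{\em J. Comput. Syst. Sci.}, 72(5), 2006.

\bibitem[Fuj86]{Fuj86}
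S.~Fujishige.
A capacity-rounding algorithm for the minimum-cost circulation problem: A dual framework of the Tardos algorithm.
{\em Math. Program.}, 35, 1986.

\bibitem[GT88]{GT88}
Z.~Galil and \'E.~Tardos.
An $O(n^2(m+n\log n)\log n)$ min-cost flow algorithm.
{\em J. ACM}, 35(2), 1988.

\bibitem[HJS26]{HJS26}
B.~Haeupler, Y.~Jiang, and T.~Saranurak.
Combinatorial minimum cost flow in almost-linear time on dense graphs.
arXiv:2610.32556, 2026.

\bibitem[HKRS97]{HKRS97}
M.~R. Henzinger, P.~N. Klein, S.~Rao, and S.~Subramanian.
Faster shortest-path algorithms for planar graphs.
{\em J. Comput. Syst. Sci.}, 55(1), 1997.

\bibitem[HLLZ26]{HLLZ26}
I.~M. Hair, G.~Z. Li, J.~Li, and J.~Zhang.
Bellman-Ford in almost-linear time.
arXiv:2607.19346, 2026.

\bibitem[II90]{II90}
H.~Imai and K.~Iwano.
Efficient sequential and parallel algorithms for planar minimum cost flow.
In {\em SIGAL International Symposium on Algorithms}, 1990.

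\bibitem[Kar24]{Kar24}
A.~Karczmarz.
Max $s,t$-flow oracles and negative cycle detection in planar digraphs.
In {\em SODA}, 2024. arXiv:2311.01094.

\bibitem[Kle05]{Kle05}
P.~N. Klein.
Multiple-source shortest paths in planar graphs.
In {\em SODA}, 2005.

\bibitem[KMNS17]{KMNS17}
H.~Kaplan, S.~Mozes, Y.~Nussbaum, and M.~Sharir.
Submatrix maximum queries in Monge matrices and partial Monge matrices, and their applications.
{\em ACM Trans. Algorithms}, 13(2), 2017.

\bibitem[KMS13]{KMS13}
P.~N. Klein, S.~Mozes, and C.~Sommer.
Structured recursive separator decompositions for planar graphs in linear time.
In {\em STOC}, 2013.

\bibitem[KMW10]{KMW10}
P.~N. Klein, S.~Mozes, and O.~Weimann.
Shortest paths in directed planar graphs with negative lengths: A linear-space $O(n\log^2n)$-time algorithm.
{\em ACM Trans. Algorithms}, 6(2), 2010.

\bibitem[KN13]{KN13}
H.~Kaplan and Y.~Nussbaum.
Min-cost flow duality in planar networks.
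arXiv:1306.6728, 2013.

\bibitem[KS19]{KS19}
A.~Karczmarz and P.~Sankowski.
Min-cost flow in unit-capacity planar graphs.
In {\em ESA}, 2019.

\bibitem[LT80]{LT80}
R.~J. Lipton and R.~E. Tarjan.
Applications of a planar separator theorem.
{\em SIAM J. Comput.}, 9(3), 1980.

\bibitem[MN95]{MN95}
G.~L. Miller and J.~Naor.
Flow in planar graphs with multiple sources and sinks.
{\em SIAM J. Comput.}, 24(5), 1995.

\bibitem[Orl93]{Orl93}
J.~B. Orlin.
A faster strongly polynomial minimum cost flow algorithm.
{\em Oper. Res.}, 41(2), 1993.

\bibitem[Orl13]{Orl13}
J.~B. Orlin.
Max flows in $O(nm)$ time, or better.
In {\em STOC}, 2013.

\bibitem[Tar85]{Tar85}
\'E.~Tardos.
A strongly polynomial minimum cost circulation algorithm.
{\em Combinatorica}, 5(3), 1985.

\bibitem[Wei97]{Wei97}
K.~Weihe.
Maximum $(s,t)$-flows in planar networks in $O(|V|\log|V|)$ time.
{\em J. Comput. Syst. Sci.}, 55(3), 1997.

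\end{thebibliography}

\end{document}
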